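\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ques}[Thm]{Question}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbG}{\mathbb{G}}
\newcommand{\mbN}{\mathbb{N}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}

\title{Torsion orders of hypersurfaces of superexponential dimension}
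\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $\varepsilon>0$ there is $\gamma>0$ such that, for large $d$, every prime $p\le(1-\varepsilon)d$ divides the torsion order of a very general complex Fano hypersurface of degree $d$ and dimension at most $d^{\gamma d}$.
\end{abstract}

\noindent\textbf{Keywords.} Torsion order; decomposition of the diagonal; Fano hypersurfaces

\noindent\textbf{MSC.} 14E08, 14C25, 14J70

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Once a variety is known to be irrational, one would like to measure how far it is from being rational. Zero-cycles provide such a measure. The \emph{torsion order} $\Tor(X)$ of a smooth projective rationally connected variety $X$ is the least positive integer $m$ for which
\[
m[\Delta_X]=[X\times z]+\Gamma\quad\text{in }\CH_{\dim X}(X\times X),
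\]
where $z$ is a zero-cycle and the support of $\Gamma$ does not dominate the first factor. It is a stable birational invariant, it is the exponent of the group of degree zero classes in $\CH_0(X_{\mbC(X)})$, and it divides the degree of every unirational parametrisation of $X$; see \cite{CL}.

This article is concerned with the primes that divide $\Tor(X)$ when $X\subset\mbP^{n+1}_{\mbC}$ is a very general Fano hypersurface of degree $d$. Here Fano means $d\le n+1$, and by very general we mean that the coefficients of an equation of $X$ are algebraically independent over $\mbQ$.

By an argument of Roitman, $\Tor(X)$ divides $d!$; see \cite{Roitman,CL}. Chatzistamatiou and Levine \cite{CL}, extending work of Koll\'ar \cite{Kollar} and Totaro \cite{Totaro}, obtained lower bounds when $n$ is at most about $3d/2$. Schreieder \cite{Sch21} proved that, for $d\ge4$, every integer $m\le d-\log_2n$ divides $\Tor(X)$. Thus a prime $p$ is detected up to dimension $2^{d-p}$. Lange and Schreieder \cite{LS} enlarged this range, but it remained exponential in $d$. For the prime $2$ the restriction on $n$ was recently removed by Hotchkiss \cite{Hotchkiss} when $d\ge5$, and by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} when $d\ge4$.

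Our main result goes beyond every exponential range, simultaneously for all primes that are not too close to $d$.

\begin{Thm}\label{thm:main}
Let $0<\varepsilon<1$ and $\gamma=1/(5\log_2(3/\varepsilon))$, and let $d$ be sufficiently large in terms of $\varepsilon$. If $X$ is a very general Fano hypersurface of degree $d$ and dimension $n\le d^{\gamma d}$, then every prime $p\le(1-\varepsilon)d$ divides $\Tor(X)$.
\end{Thm}

In other words, a sublogarithmic degree is enough.

\begin{Cor}\label{cor:loglog}
For every $0<\varepsilon<1$ there is a constant $C$ with the following property. If $X$ is a very general Fano hypersurface of dimension $n\ge3$ and degree
\[
d\ge C\,\frac{\log n}{\log\log n},
\]
then every prime $p\le(1-\varepsilon)d$ divides $\Tor(X)$.
\end{Cor}

We deduce these statements from an effective one. The difficulty lies with the primes $p>d/2$, which fall under its second part.

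\begin{Thm}\label{thm:effective}
Let $X$ be a very general Fano hypersurface of degree $d\ge7$ and dimension $n$, and let $p\le d-2$ be a prime. Then $p$ divides $\Tor(X)$ in each of the following cases.
\begin{itemize}
\item[\rm(1)] $d\ge2p+2$.
\item[\rm(2)] $n\le p^{r-2}$, where $\displaystyle r=\left\lfloor\frac{d-4}{4\log_2\bigl(3d/(d-p)\bigr)}\right\rfloor$.
\end{itemize}
\end{Thm}

For primes below two thirds of the degree, the same construction gives a better exponent.

\begin{Thm}\label{thm:twothirds}
Let $X$ be a very general Fano hypersurface of degree $d\ge7$ and dimension $n$. If $p\le 2d/3-1$ is a prime and $n\le p^{\lfloor d/2\rfloor-4}$, then $p$ divides $\Tor(X)$.
\end{Thm}

For example, in degree $30$ the bound of \cite{Sch21} quoted above detects the prime $19$ up to dimension $2^{11}$, while Theorem~\ref{thm:twothirds} detects it up to dimension $19^{11}$.

We do not remove the restriction on the dimension altogether when $p>d/2$, and we prove nothing about $p=d-1$. In particular we leave open the following question. Its first case, $(d,p)=(3,2)$, asks whether very general cubics fail to have a decomposition of the diagonal.

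\begin{Ques}
Let $p$ be a prime with $d/2<p<d$. Does $p$ divide the torsion order of a very general Fano hypersurface of degree $d$ in every dimension $n\ge3$?
\end{Ques}

\paragraph*{The method of proof.}
We use the specialisation method of Voisin \cite{Voisin} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}, in the form for open varieties found in \cite{LS}. Following Koll\'ar \cite{Kollar} and Totaro \cite{Totaro}, we specialise to characteristic $p$, where the obstruction is seen by a differential form. That form comes from a Milnor symbol which becomes divisible by $p$ at infinity. This way of producing obstructions is due to Schreieder \cite{Sch19,Sch21}. He works with Fermat--Pfister forms, which have $2^r$ terms for a symbol of length $r$. In characteristic $p$ any $p$-dependence among the entries kills the symbol, and this leaves room for about $p^r$ terms.

It remains to fit so many terms into an equation of degree $d$. As in \cite{BBPZ}, we index the coordinates $X_a$ of the ambient space by monomials $u^a$ and rescale the differences $X_a-u^a$ with suitable weights. The $p$-th powers of these differences must then occur in the equation. They cannot be obtained as $p$-th powers of quadrics when $2p>d$. We therefore single out fewer than $d/2$ quadratic relations among the $X_a$ and turn them into new variables, as in Mori's degeneration \cite{Mori} used in \cite{Kollar}. These variables are not raised to the $p$-th power, but become further entries of the symbol. Modulo these few relations, all the required $p$-th powers can be written in degree $d$, one after another. The combinatorics is done in Section~\ref{sec:exponents} and the geometry in Section~\ref{sec:torsion}.

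\section{Sets of exponents}\label{sec:exponents}

In this section and in Sections~\ref{sec:special} and~\ref{sec:degeneration}, we fix a prime $p$ and an integer $d\ge7$.

\subsection{Admissible data}

An \emph{addition chain} of length $\ell\ge0$ for a positive integer $s$ is a sequence $1=s_0<s_1<\dots<s_\ell=s$ in which each $s_j$ with $j\ge1$ is the sum of two earlier terms, possibly equal. The binary expansion of $s$ gives one of length at most $2\log_2s$.

\begin{Def}\label{def:admissible}
A quadruple of integers $(\kappa,s,\ell,r)$ with $\kappa,s\ge1$, $\ell\ge0$ and $r\ge4$ is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(a)] $p\nmid\kappa$, and $q:=(p+\kappa)/s$ is an integer.
\item[(b)] $2\kappa\le d-p$ and $\kappa+q\le d-p$.
\item[(c)] $s$ has an addition chain of length $\ell$.
\item[(d)] $r\ell\le p-2$ and $2r\ell+4\le d$.
\end{itemize}
\end{Def}

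Admissibility is preserved when $r$ is replaced by any $r'$ with $4\le r'\le r$.

Fix an admissible quadruple and an addition chain $(s_j)$ as in (c). Let $e_1,\dots,e_r$ be the standard basis of $\mbZ^r$ and $\one=e_1+\dots+e_r$. For $a,b\in\mbN^r$ we write $|a|=\sum a_i$, and $b\le a$ if $b_i\le a_i$ for all $i$. A subset $I\subset\mbN^r$ is a \emph{lower set} if $b\le a\in I$ implies $b\in I$. We set
\[
\one'=e_1+\dots+e_{\lfloor r/2\rfloor},\qquad\one''=\one-\one',
\]
and
\begin{align*}
H&=\{s_je_i\mid1\le i\le r,\ 1\le j\le\ell\},\\
J_r&=\{a\in\mbN^r\mid a\le\one'\text{ or }a\le\one''\},\\
S_r&=\{a\in\{0,\dots,p-1\}^r\mid\text{at least two coordinates of $a$ are zero}\}.
\end{align*}
Then $\#H=r\ell$. Both $J_r$ and $S_r$ are lower sets, and $J_r\subset S_r$ since $r\ge4$.

\begin{Def}
An \emph{exponent set of rank $r$} is a set $\mcA=I\cup H$, where $I$ is a lower set with $J_r\subset I\subset S_r$. We decompose it as
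\[
\mcA=\{0,e_1,\dots,e_r\}\sqcup H\sqcup P .
\]
Thus $P\subset I$, and $|a|\ge2$ for $a\in P$. We say that $b\in\mcA$ \emph{precedes} $a\in P$ if $b\notin P$ or $|b|<|a|$.
\end{Def}

\begin{Lem}\label{lem:size}
Let $(\kappa,s,\ell,r)$ be admissible and $d-1\le n\le p^{r-2}$. Then for some $r'$ with $4\le r'\le r$ there is an exponent set of rank $r'$ with exactly $n+1$ elements.
\end{Lem}

\begin{proof}
We can pass from $J_{r'}$ to $S_{r'}$ through lower sets by adding one point at a time. Hence every integer between $\#J_{r'}+r'\ell$ and $\#S_{r'}$ is the cardinality of an exponent set of rank $r'$.

The set $S_r$ contains $e_r$ and the $p^{r-2}$ vectors in $\{0,\dots,p-1\}^r$ whose last two coordinates vanish, so $n+1\le\#S_r$. Let $r'\ge4$ be minimal with $n+1\le\#S_{r'}$. We must check that $\#J_{r'}+r'\ell\le n+1$.

Suppose that $r'=4$. Then $\#J_4+4\ell=7+4\ell\le d\le n+1$, where we use $d\ge7$ if $\ell=0$ and condition (d) if $\ell\ge1$.

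Suppose that $r'=m+1$ with $m\ge4$. Counting the vectors with entries in $\{0,1\}$ and the remaining multiples of $e_1$ gives
\[
\#S_m\ge(2^m-m-1)+(p-2).
\]
We have $\#J_{m+1}=2^{\lfloor(m+1)/2\rfloor}+2^{\lceil(m+1)/2\rceil}-1\le2^m-m-1$. Indeed, both sides equal $11$ for $m=4$, and when $m$ increases by one the left side at most doubles while the right side at least doubles. As $r'\ell\le p-2$, we obtain $\#J_{r'}+r'\ell\le\#S_m<n+1$.
\end{proof}

\subsection{Monomials of prescribed weight}

Let $\mcA$ be an exponent set. We introduce a variable $X_a$ for each nonzero $a\in\mcA$ and put $X_0=1$. The \emph{weight} of a monomial $X_{b_1}\cdots X_{b_m}$ is $b_1+\dots+b_m\in\mbN^r$.

\begin{Lem}\label{lem:monomials}
For each $a\in P$ there are monomials $f_a$ and $g_a$, involving only variables $X_b$ with $b$ preceding $a$, such that
\begin{itemize}
\item[\rm(1)] $f_a$ has weight $\kappa a$ and degree at most $d-p$;
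\item[\rm(2)] $g_a$ has weight $(p+\kappa)a$ and degree at most $d$.
\end{itemize}
\end{Lem}

\begin{proof}
Every $b\in\mbN^r$ with $b\le a$ and $b\ne a$ belongs to $\mcA$ and precedes $a$. For (1) we choose $i$ with $a_i>0$ and take $f_a=(X_{e_i}X_{a-e_i})^\kappa$, which has degree $2\kappa\le d-p$.

We prove (2). If $q|a|\le d$, we take $g_a=\prod_iX_{se_i}^{\,qa_i}$. Its weight is $qsa=(p+\kappa)a$, and each $se_i$ lies in $\mcA\setminus P$.

Suppose that $q|a|>d$. Since $p+\kappa\le d-q$, we have
\[
(p+\kappa)|a|\le d|a|-q|a|<d(|a|-1).
\]
List $(p+\kappa)a_1$ copies of $e_1$, then $(p+\kappa)a_2$ copies of $e_2$, and so on, and deal the entries of this list cyclically into $d$ piles. Let $b_1,\dots,b_d$ be the sums of the piles. Each pile has at most $\lceil(p+\kappa)a_i/d\rceil\le a_i$ copies of $e_i$, and at most $\lceil(p+\kappa)|a|/d\rceil\le|a|-1$ entries in all. Hence $b_j\le a$ and $b_j\ne a$ for all $j$, and we take $g_a=X_{b_1}\cdots X_{b_d}$.
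\end{proof}

\section{Divisibility of the torsion order}\label{sec:torsion}

We need torsion orders of varieties which are not proper.

\begin{Def}
Let $V$ be an integral variety over an algebraically closed field $k$, and let $\delta_V\in\CH_0(V_{k(V)})$ be the class of the $k(V)$-point given by the generic point. We define $\Tor(V)$ to be the order of $\delta_V$ in the cokernel of $\CH_0(V)\to\CH_0(V_{k(V)})$. It may be infinite, in which case we regard it as divisible by every integer.
\end{Def}

By the localisation sequence, a positive integer $m$ is a multiple of $\Tor(V)$ if and only if
\begin{equation}\label{eq:decomposition}
m[\Delta_V]=[V\times z]+\Gamma\quad\text{in }\CH_{\dim V}(V\times V)
\end{equation}
for a zero-cycle $z$ and a cycle $\Gamma$ supported on $D\times V$ with $D\subsetneq V$ closed. So the definition agrees with the one in Section~\ref{sec:intro}. If $V'\subset V$ is open and nonempty, then $\Tor(V')$ divides $\Tor(V)$.

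The next lemma is standard (compare \cite{Voisin,CTP,LS}), and we recall its proof.

\begin{Lem}\label{lem:specialisation}
Let $R$ be a discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$. Let $\mcU$ be a smooth separated $R$-scheme of finite type whose two fibres are geometrically integral. Then $\Tor(\mcU_k)$ divides $\Tor(\mcU_{\overline K})$.
\end{Lem}

\begin{proof}
Suppose that \eqref{eq:decomposition} holds for $V=\mcU_{\overline K}$. We may replace $K$ by a finite extension and $R$ by a discrete valuation ring of that extension dominating it, since this does not change $\mcU_k$. So we may assume that the relation holds over $K$ and that $z$ is supported on $K$-points.

Apply the specialisation homomorphism \cite[\S20.3]{Fulton} for $\mcU\times_R\mcU$, which sends a subvariety to the special fibre of its closure. The diagonal specialises to the diagonal. For a $K$-point $x$, the cycle $[\mcU_K\times x]$ specialises to $[\mcU_k\times x_0]$ if $x$ extends to an $R$-point with reduction $x_0$, and to zero otherwise. The cycle $\Gamma$ specialises to a cycle on $\overline D_k\times\mcU_k$, and $\dim\overline D_k<\dim\mcU_k$. Thus \eqref{eq:decomposition} holds for $\mcU_k$ with the same $m$.
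\end{proof}

\subsection{The special fibre}\label{sec:special}

We fix an admissible quadruple $(\kappa,s,\ell,r)$, an exponent set $\mcA$ of rank $r$, and an algebraically closed field $k$ of characteristic $p$. We put $\eta=\#H+1$, so that $1\le\eta<p$ by Definition~\ref{def:admissible}(d). Consider
\[
\mbG_m^r\times\mbG_m^H\times\mbA^P\times\mbA^1
\]
over $k$, with coordinates $u_1,\dots,u_r$, $(z_h)_{h\in H}$, $(y_a)_{a\in P}$ and $y$. We set $u_0=(u_1\cdots u_r)^{-1}$ and let $Z$ be the closed subscheme defined by
\begin{equation}\label{eq:special}
\sum_{i=0}^ru_i+\sum_{h\in H}z_h^{\eta}+\sum_{a\in P}u_0u^{\kappa a}y_a^p+y^p+y\prod_{h\in H}z_h=0 .
\end{equation}
The derivative with respect to $y$ is the unit $\prod z_h$. Hence $Z$ is finite \'etale of degree $p$ over $\mbG_m^r\times\mbG_m^H\times\mbA^P$, and in particular it is smooth. Let $U$ be a connected component of $Z$.

We denote by $x_1,\dots,x_\rho$ the torus coordinates $u_1,\dots,u_r,(z_h)$, where $\rho=r+\#H$. We call the last term of \eqref{eq:special} the \emph{mixed term} and the other terms \emph{pure}. Each pure term has the form $x^\lambda w^p$ with $\lambda\in\mbZ^\rho$ and $w\in\{1,y\}\cup\{y_a\mid a\in P\}$.

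\begin{Lem}\label{lem:distinct}
The exponents $\lambda$ of the pure terms are pairwise distinct modulo $p$.
\end{Lem}

\begin{proof}
Let $(e'_h)$ be the standard basis of $\mbZ^H$. After adding $(\one,0)$, the exponents in $\mbZ^r\oplus\mbZ^H$ form two groups:
\[
(\kappa a,0)\quad(a\in P\cup\{0\}),\qquad\text{and}\qquad(\one,0),\quad(\one+e_i,0),\quad(\one,\eta e'_h).
\]
The members of the first group are distinct modulo $p$ because $p\nmid\kappa$ and $P\subset S_r\setminus\{0\}$. Those of the second are distinct because $p\nmid\eta$. Finally, among the first $r$ coordinates, at least two vanish modulo $p$ in the first group, and at most one does in the second.
\end{proof}

We write $K^M_*$ for Milnor $K$-theory and $\partial_v$ for the tame symbol of a discrete valuation $v$. We use two known results.
\begin{itemize}
\item (Bloch--Kato--Gabber \cite[Theorem~2.1]{BK}.) For every field $E$ of characteristic $p$, the map
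\[
K^M_\rho(E)/p\to\Omega^\rho_{E/\mbF_p},\qquad\{\xi_1,\dots,\xi_\rho\}\mapsto\frac{d\xi_1}{\xi_1}\wedge\dots\wedge\frac{d\xi_\rho}{\xi_\rho},
\]
is injective.
\item (Weil reciprocity; see \cite[Proposition~2.2 and Remark~2.4]{Rost}.) If $\overline C$ is a regular proper integral curve over a field $L$ and $\beta\in K^M_{\rho+1}(L(\overline C))$, then
\[
\sum_{c}N_{L(c)/L}(\partial_c\beta)=0\quad\text{in }K^M_\rho(L),
\]
where $c$ runs over the closed points of $\overline C$.
\end{itemize}

\begin{Lem}\label{lem:infinity}
Let $E\supset k$ be a field with a discrete valuation $v$ which is trivial on $k$, and let $E_v$ be the residue field. Consider an $E$-point of $Z$ which does not extend to the valuation ring of $v$, and denote its coordinates again by $x_i,y_a,y$. Then
\[
\partial_v\{\varphi,x_1,\dots,x_\rho\}\in pK^M_\rho(E_v)\qquad\text{for every }\varphi\in E^\times .
\]
\end{Lem}

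\begin{proof}
Let $\mu\in\mbZ\cup\{\infty\}$ be the valuation of the mixed term. We claim that some pure term has valuation less than $\mu$.

Assume the contrary. Then $v(u_i)\ge\mu$ for $0\le i\le r$, and $\sum_{i=0}^rv(u_i)=0$ gives $\mu\le0$. We also have $v(z_h)\ge\mu/\eta$ and $v(y)\ge\mu/p$, so
\[
\mu=v(y)+\sum_{h\in H}v(z_h)\ge\Bigl(\frac1p+1-\frac1\eta\Bigr)\mu .
\]
Since $\eta<p$, this gives $\mu\ge0$. Hence $\mu=0$. The numbers $v(u_0),\dots,v(u_r)$ are nonnegative with sum zero, so they all vanish. The same applies to $v(y)$ and the $v(z_h)$. The remaining pure terms then show that $v(y_a)\ge0$ for all $a$. So the point extends to the valuation ring, and this contradiction proves the claim.

Choose a uniformiser $\pi$ and an indeterminate $\tau$. Define a homomorphism $\ini\colon E^\times\to E_v(\tau)^\times$ by $\ini(\pi^mf)=\tau^m\bar f$, where $f$ is a unit with residue $\bar f$, and put $\xi_i=\ini(x_i)$. By the claim, all the terms of least valuation in \eqref{eq:special} are pure. Their leading coefficients sum to zero, so we obtain a relation
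\begin{equation}\label{eq:dependence}
\sum_{\lambda\in\Lambda}\xi^\lambda w_\lambda^p=0,\qquad w_\lambda\in E_v(\tau)^\times .
\end{equation}
Here $\Lambda\subset\mbZ^\rho$ is nonempty, and its elements are distinct modulo $p$ by Lemma~\ref{lem:distinct}.

It follows that $d\xi_1\wedge\dots\wedge d\xi_\rho=0$. Otherwise there would be derivations $D_1,\dots,D_\rho$ of $E_v(\tau)$ with $D_i\xi_j=\delta_{ij}\xi_j$. The terms of \eqref{eq:dependence} would be nonzero common eigenvectors of the $\mbF_p$-linear maps $D_i$, with distinct systems of eigenvalues $\lambda\bmod p$, and such vectors cannot sum to zero. By the Bloch--Kato--Gabber theorem, $\{\xi_1,\dots,\xi_\rho\}$ is therefore divisible by $p$ in $K^M_\rho(E_v(\tau))$.

Finally, we have
\[
\partial_v\{\varphi,x_1,\dots,x_\rho\}=\partial_\tau\{\ini(\varphi),\xi_1,\dots,\xi_\rho\},
\]
where $\partial_\tau$ is the tame symbol at $\tau=0$. Indeed, both sides are multiplicative in each entry, and they agree when every entry is $\pi$ or a unit. The right side is divisible by $p$.
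\end{proof}

\begin{Prop}\label{prop:special}
The prime $p$ divides $\Tor(U)$.
\end{Prop}

\begin{proof}
Let $L=k(U)$. For a closed point $Q\in U_L$ we set
\[
\Phi(Q)=N_{L(Q)/L}\{x_1(Q),\dots,x_\rho(Q)\}\in K^M_\rho(L)/p,
\]
and we extend $\Phi$ linearly to zero-cycles.

We show that $\Phi$ factors through $\CH_0(U_L)$. Let $\nu\colon C\to U_L$ be the normalisation of a closed integral curve, $\overline C$ its regular proper model, and $\varphi\in L(C)^\times$. Put $\beta=\{\varphi,x_1,\dots,x_\rho\}$. At a closed point $c\in C$ the $x_i$ are units, so $\partial_c\beta=\operatorname{ord}_c(\varphi)\{x_1(c),\dots,x_\rho(c)\}$. By the projection formula,
\[
\Phi(\nu_*\operatorname{div}\varphi)=\sum_{c\in C}N_{L(c)/L}(\partial_c\beta)\pmod p .
\]
The morphism $C\to Z_L$ is finite. Hence for $c\in\overline C\setminus C$ the induced $L(C)$-point of $Z$ does not extend to $\mathcal O_{\overline C,c}$, and $\partial_c\beta$ is divisible by $p$ by Lemma~\ref{lem:infinity}. Weil reciprocity now gives $\Phi(\nu_*\operatorname{div}\varphi)=0$.

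Every element of $k^\times$ is a $p$-th power, so $\Phi$ vanishes on the image of $\CH_0(U)$. On the other hand $\Phi(\delta_U)=\{x_1,\dots,x_\rho\}$. This class is nonzero, since $U$ is \'etale over $\mbG_m^\rho\times\mbA^P$ and hence $dx_1\wedge\dots\wedge dx_\rho\ne0$ on $U$. So $\Phi(\delta_U)$ has order $p$, and the assertion follows.
\end{proof}

\subsection{The degeneration}\label{sec:degeneration}

\begin{Prop}\label{prop:degeneration}
Let $(\kappa,s,\ell,r)$ be admissible and let $\mcA$ be an exponent set of rank $r$ with $n+1$ elements. Then $p$ divides the torsion order of a very general complex hypersurface of degree $d$ and dimension $n$.
\end{Prop}

\begin{proof}
We use $X_a$, for $a\in\mcA\setminus\{0\}$, and one more variable $y$ as coordinates on $\mbA^{n+1}$.

\emph{The base ring.} Let $D=\max_{a\in P}|a|$, and put
\[
w(a)=(p+1)^{D-|a|}\quad(a\in P),\qquad N=(p+1)^D .
\]
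Let $k$ be an algebraic closure of a purely transcendental extension of $\mbF_p$ of transcendence degree $\binom{n+1+d}{d}$, let $W(k)$ be its ring of Witt vectors, and set
\[
R=W(k)[t]/(t^N-p).
\]
This is a discrete valuation ring with uniformiser $t$ and residue field $k$. Let $K$ be its fraction field. Let $G$ be a polynomial of degree $d$ in the $n+1$ coordinates whose $\binom{n+1+d}{d}$ coefficients are lifts to $W(k)$ of a transcendence basis of $k$. These coefficients are algebraically independent over $\mbQ$.

\emph{New coordinates.} By the definition of an addition chain, each $h=s_je_i\in H$ can be written as $h=h'+h''$ with $h',h''\in\{s_0e_i,\dots,s_{j-1}e_i\}$. We fix such expressions and define $u_i,z_h,y_a$ by
\begin{equation}\label{eq:coordinates}
X_{e_i}=u_i,\qquad X_h=X_{h'}X_{h''}+t^Nz_h\quad(h\in H),\qquad X_a=u^a+t^{w(a)}y_a\quad(a\in P).
\end{equation}
This substitution is triangular, so $u_i,z_h,y_a,y$ form a system of coordinates on $\mbA^{n+1}_K$. Let $B=R[u_i,z_h,y_a,y]$. Every $X_b$ lies in $B$ and is congruent to $u^b$ modulo $t$. More precisely, induction along the addition chain gives $X_h\equiv u^h\pmod{t^N}$ for $h\in H$. By the choice of the weights, we therefore have for every $a\in P$
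\begin{equation}\label{eq:congruences}
p\equiv0\quad\text{and}\quad X_b\equiv u^b\ \text{ for all $b$ preceding $a$}\pmod{t^{(p+1)w(a)}B}.
\end{equation}
Let $f_a$ and $g_a$ be as in Lemma~\ref{lem:monomials}. Modulo $t^{(p+1)w(a)}B$, the congruences \eqref{eq:congruences} give
\[
f_aX_a^p-g_a\equiv u^{\kappa a}\bigl(u^a+t^{w(a)}y_a\bigr)^p-u^{(p+\kappa)a}\equiv t^{pw(a)}u^{\kappa a}y_a^p .
\]
Since $w(a)\ge1$, it follows that
\begin{equation}\label{eq:pth}
F_a:=t^{-pw(a)}(f_aX_a^p-g_a)\in B,\qquad F_a\equiv u^{\kappa a}y_a^p\pmod{tB}.
\end{equation}

\emph{The equation.} We define
\[
F=1+\sum_{a\in P}F_a+X_{\one'}X_{\one''}\Bigl(\sum_{i=1}^ru_i+\sum_{h\in H}z_h^\eta+y^p+y\prod_{h\in H}z_h\Bigr)+tG\ \in B .
\]
We compute its degree in the original coordinates $X_a,y$. Each $F_a$ has degree at most $d$ by Lemma~\ref{lem:monomials}, and each $z_h$ has degree $2$. The four kinds of terms in the bracket, multiplied by $X_{\one'}X_{\one''}$, have degrees
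\[
3,\qquad2r\ell+4,\qquad p+2,\qquad2r\ell+3 .
\]
All of these are at most $d$ by Definition~\ref{def:admissible}. Thus $F-tG$ has degree at most $d$, and its coefficients lie in the number field $\mbQ(t)$. It follows that $F$ has degree $d$ and that its coefficients are algebraically independent over $\mbQ$.

Let $X\subset\mbP^{n+1}_K$ be the hypersurface defined by the homogenisation of $F$. It is smooth and geometrically integral. The field $\overline K$ has the cardinality of the continuum. Hence there is an isomorphism $\overline K\cong\mbC$ which takes the coefficients of $F$ to any prescribed algebraically independent complex numbers. It is therefore enough to show that $p$ divides $\Tor(X_{\overline K})$.

\emph{The special fibre.} By \eqref{eq:pth} and the congruence $X_{\one'}X_{\one''}\equiv u_1\cdots u_r\pmod{tB}$, the reduction of $F$ modulo $t$ is $u_1\cdots u_r$ times the left side of \eqref{eq:special}. Consider the subscheme of $\Spec B$ on which $F$ vanishes and on which all $u_i$, all $z_h$ and $\partial F/\partial y$ are invertible. It is smooth over $R$ and its special fibre is $Z$. Let $\mcU$ be the open subscheme obtained by removing $Z\setminus U$. Then $\mcU_k=U$. The generic fibre $\mcU_K$ is nonempty by flatness, and \eqref{eq:coordinates} identifies it with an open subset of $X$. By Proposition~\ref{prop:special} and Lemma~\ref{lem:specialisation},
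\[
p\ \mid\ \Tor(U)\ \mid\ \Tor(\mcU_{\overline K})\ \mid\ \Tor(X_{\overline K}).\qedhere
\]
\end{proof}

\begin{Rem}
The special fibre does not depend on $G$. We may take instead any $G$ with integer coefficients for which $X$ is smooth of degree $d$. This gives smooth hypersurfaces over the number field $\mbQ(p^{1/N})$ whose torsion order over $\mbC$ is divisible by $p$.
\end{Rem}

\subsection{Proofs of the main results}

\begin{Thm}\label{thm:general}
Let $p$ be a prime, $d\ge7$, and let $(\kappa,s,\ell,r)$ be admissible. Then $p$ divides the torsion order of a very general Fano hypersurface of degree $d$ and dimension $n\le p^{r-2}$.
\end{Thm}

\begin{proof}
We have $n\ge d-1$ since the hypersurface is Fano. The assertion follows from Lemma~\ref{lem:size} and Proposition~\ref{prop:degeneration}.
\end{proof}

The results of Section~\ref{sec:intro} follow by choosing the quadruple.

\begin{proof}[Proof of Theorem~\ref{thm:effective}]
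Suppose that $d\ge2p+2$. Then $(1,1,0,r)$ is admissible for every $r\ge4$, with $q=p+1$. Taking $r$ large in Theorem~\ref{thm:general} proves (1).

To prove (2) we may therefore assume that $d\le2p+1$, so that $p\ge3$. Put
\[
q=\Bigl\lfloor\frac{d-p}2\Bigr\rfloor\ge1,\qquad s=\Bigl\lceil\frac{p+1}q\Bigr\rceil,\qquad\kappa=qs-p .
\]
Then $1\le\kappa\le q\le(p+1)/2<p$ and $2q\le d-p$, so conditions (a) and (b) of Definition~\ref{def:admissible} hold. Since $q\ge(d-p)/3$, we have
\[
s\le\frac pq+1\le\frac{3d}{d-p}.
\]
Hence $s$ has an addition chain of length $\ell\le2\log_2(3d/(d-p))$. For $r$ as in the statement we get $r\ell\le(d-4)/2\le p-3/2$, which gives (d) because $r\ell$ is an integer. Finally $p^{r-2}\ge n\ge d-1>p$ forces $r\ge4$. Thus $(\kappa,s,\ell,r)$ is admissible and Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twothirds}]
By Theorem~\ref{thm:effective}(1) we may assume that $d\le2p+1$, so that $p$ is odd. Take $(\kappa,s,\ell,r)=(1,2,1,\lfloor d/2\rfloor-2)$. Then $q=(p+1)/2$, and condition (b) follows from $p\le2d/3-1$. Condition (d) and the inequality $r\ge4$ follow as in the preceding proof. We conclude by Theorem~\ref{thm:general}.
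\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $d\ge\max\{7,2/\varepsilon\}$ and let $p\le(1-\varepsilon)d$ be a prime. Then $p\le d-2$. If $d\ge2p+2$, we apply Theorem~\ref{thm:effective}(1). Otherwise $p\ge(d-1)/2$. As $d-p\ge\varepsilon d$, the integer $r$ of Theorem~\ref{thm:effective}(2) satisfies
\[
r-2\ge\frac{d-4}{4\log_2(3/\varepsilon)}-3=\frac54\gamma(d-4)-3 .
\]
Hence $p^{r-2}\ge d^{\gamma d}$ once $d$ is large in terms of $\varepsilon$, and Theorem~\ref{thm:effective}(2) applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:loglog}]
Let $d_0\ge1$ be such that Theorem~\ref{thm:main} holds for $d\ge d_0$, and put $C=\max\{d_0,2/\gamma\}$. For $x=\log n>1$ we have $x/\log x\ge\sqrt x>1$. So $d\ge Cx/\log x$ implies $d\ge d_0$ and $\log d\ge\frac12\log x$. Therefore $\gamma d\log d\ge x$, that is, $n\le d^{\gamma d}$, and Theorem~\ref{thm:main} applies.
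\end{proof}

\end{document}
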